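\documentclass[a4paper]{article}
\usepackage{hyperref}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{\bf Precision Limits of Noisy Quantum Sensors:\\ the Bounded Memory Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the growth exponent of the optimal Fisher information of $n$
uses of a finite-dimensional quantum channel, when measurements and classical
feedback are free but the ancilla is absent or has a fixed dimension. The
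Heisenberg limit is attainable if and only if an exact error-correcting code
carries the signal, and the best such code gives the sharp constant. In
general the exponent is a rational number in $[1,2]$, computed from one use of
the channel. Every such number occurs, and so does the law $n\log n$. Every
non-unitary qubit channel without ancilla obeys the standard quantum limit,
which answers two questions of Zhou. The classification extends to Lindblad
equations.
\end{abstract}

\noindent\textbf{Keywords.} Quantum metrology, Heisenberg limit, feedback
control, quantum error correction, quantum trajectories

\section{Introduction}
This article deals with the estimation of a real parameter $\theta$, close to
$0$, which enters the dynamics of a \emph{noisy} quantum system. One use of
the system is described by a channel
\[
\Lambda_\theta(\rho)=\Tr_\cE\,V_\theta\rho V_\theta^*,\qquad
V_\theta:\cH\to\cK\otimes\cE .
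\]
The input space $\cH$, the output space $\cK$ and the environment $\cE$ are
finite-dimensional, the first two of dimension at least 2. The isometries
$V_\theta$ are assumed differentiable at $\theta=0$. We write $V=V_0$, a dot
denotes the derivative at $0$, and we exclude the trivial case
$\dot\Lambda=0$. The \emph{Kraus operators}, the \emph{Kraus span} and the
\emph{signal Hamiltonian} are
\[
K_e=(1\otimes\bra e)V\quad(e\in\cE),\qquad
\cS=\operatorname{span}\{K_e^*K_{e'}\},\qquad H=iV^*\dot V .
\]

A \emph{strategy} with $n$ uses starts from a state on $\cH$. Between two uses
the controller applies a quantum instrument from $\cK$ to $\cH$, and after the
last use it makes a measurement. These operations have finitely many outcomes,
are independent of $\theta$, and may depend in any way on the earlier
outcomes. If $p_\theta$ is the law of the whole record $y$, the quantity to be
maximized is the \emph{Fisher information}, and we set
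\[
F_n=\sup_{\text{strategies}}\ \sum_{p_0(y)>0}\frac{\dot p(y)^2}{p_0(y)} .
\]
Since the last measurement is free, this is also the optimal quantum Fisher
information \cite{BC}. The classical memory is unlimited, but no quantum
system bypasses the channel. A noiseless ancilla of dimension $m$ is included
by replacing $V_\theta$ with $V_\theta\otimes1_m$. A noisy ancilla, or a fixed
number of parallel probes, is included in the same way. The laws
$F_n\asymp n^2$ and $F_n\asymp n$ are called the \emph{Heisenberg limit} and
the \emph{standard quantum limit}.

When noiseless ancillas are unlimited, the problem is solved and only these
two laws occur: the first if $H\notin\cS$, where it is reached by error
correction, and the second if $H\in\cS$ \cite{DM,ZJ,KGAD}. The same holds for
Lindblad equations \cite{DCS,ZZPJ}. Such ancillas are rarely available, and
without them the results are partial. Sufficient conditions for the Heisenberg
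limit are given in \cite{LZCJ,LY,LZ}, and \cite{ZMJ} replaces the ancilla by
many entangled probes. The article \cite{LZCJ} also contains a model with no
useful ancilla-free code, but does not exclude other strategies. On the
converse side, Santos and Nimmrichter \cite{SN} bound $F_n$ by $n$ times a
one-step information gain, which is useful when that gain is finite. The work
closest to ours is that of Zhou \cite{Zhou}, on non-unitary qubit channels
without intermediate measurements. It gives the bound $O(n)$ for unital
controls and $O(n^{3/2})$ for general ancilla-free controls. It leaves open
whether $n^{3/2}$ is tight, whether measurement and feed-forward can restore
the Heisenberg limit, what happens in higher dimension, and how the answer
depends on the size of the ancilla.

Our purpose is to find the exponent of $F_n$ for every channel. To each plane
$W\subset\cH$ we attach a signal strength $g(W)$ and a leakage $\ell(W)$,
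which vanishes exactly when $W$ is an error-correcting code. Let $g_*$ be the
largest signal strength of a code, and let $\gamma\in[0,\infty]$ be the best
exponent in the inequality $g\leq C\ell^\gamma$. We prove that
$F_n/n^2\to g_*^2$ and that
\begin{equation}\label{eq:main}
\begin{array}{ll}
F_n\asymp n^{2-2\gamma} & \text{if } 0\leq\gamma<1/2,\\[2pt]
cn\leq F_n\leq Cn\log n & \text{if } \gamma=1/2,\\[2pt]
F_n\asymp n & \text{if } \gamma>1/2.
\end{array}
\end{equation}

The article is arranged as follows. Section \ref{sec:discrete} contains the
proof of (\ref{eq:main}), which is our main result (Proposition
\ref{prop:main}). For the upper bound, we propagate the final score backwards,
like the adjoint vector of an optimal control problem, and we let a fictitious
observer measure the environment. The state and the adjoint vector then span a
random plane, and the leakage of this plane is paid for by a loss of area. The
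contraction of areas along quantum trajectories comes from the theory of
purification \cite{MK,BFPP}. The new ingredient is a regularized area estimate
which holds for the adjoint vector under arbitrary feedback. In section
\ref{sec:examples}, we settle the two questions of \cite{Zhou} on qubits, and
we show that the Heisenberg limit may need an ancilla as large as the probe.
We also realize every rational exponent and the law $n\log n$. Section
\ref{sec:lindblad} treats continuous time, and the last section discusses the
physical meaning of the results.

\section{The discrete-time case}\label{sec:discrete}
We write $\|\cdot\|$ for the vector and operator norms and $\|\cdot\|_2$ for
the Hilbert--Schmidt norm. Scalar products are antilinear in the first
variable. Positive constants $c,C$ may depend on the channel, but never on
$n$, on the strategy or on the plane under consideration.

\subsection{The invariants}
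A \emph{plane} is a two-dimensional complex subspace $W\subset\cH$, identified
with its orthogonal projector $P_W$. For an operator $A$ on $\cH$, let $A_W$
be its compression to $W$ and $A_W^0$ the traceless part of $A_W$. If a linear
map $K$ restricted to $W$ has singular values $\mu_1\geq\mu_2$, we set
$\Delta_W(K)=\mu_1-\mu_2$. By Weyl's inequalities,
\begin{equation}\label{eq:weyl}
|\Delta_W(K)-\Delta_W(K')|\leq 2\|(K-K')P_W\| .
\end{equation}
The two invariants of a plane are:
\begin{itemize}
\item the \emph{signal strength} $g(W)\geq0$, which is the difference between
the two eigenvalues of $H_W$;
\item the \emph{leakage} $\ell(W)=\max\sum_e\Delta_W(K_e)^2\in[0,2]$, the
maximum being taken over the orthonormal bases $(e)$ of $\cE$.
\end{itemize}
We call $W$ a \emph{code} if it satisfies the Knill--Laflamme conditions
\cite{KL}, that is, $A_W^0=0$ for all $A\in\cS$.

\begin{lemma}\label{lem:basic}
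(i) The functions $g$ and $\sqrt\ell$ are Lipschitz and semialgebraic.\\
(ii) For every unit vector $e$, one has
$\|(K_e^*K_e)_W^0\|_2^2\leq\ell(W)\Tr(K_e^*K_e)_W$.\\
(iii) For $A\in\cS$, one has $\|A_W^0\|_2\leq C_A\sqrt{\ell(W)}$. Moreover
$\ell(W)=0$ if and only if $W$ is a code.
\end{lemma}
\begin{proof}
Nearby planes are related by a unitary $U$ close to the identity, and
$\Delta_{UW}(K)=\Delta_W(KU)$. Thus (i) follows from Weyl's inequalities and
the Tarski--Seidenberg theorem. The left side in (ii) equals
$\frac12(\mu_1^2-\mu_2^2)^2\leq\Delta_W(K_e)^2(\mu_1^2+\mu_2^2)$, and $e$
belongs to some orthonormal basis. By polarization the operators $K_e^*K_e$
span $\cS$, which gives the bound in (iii). Conversely, on a code every
$\Delta_W(K_e)$ vanishes.
\end{proof}

For $r\geq0$ we set
\[
\Gamma(r)=\max\{g(W):\ \ell(W)\leq r\},\qquad g_*=\Gamma(0),
\]
with $\max\emptyset=0$. The function $\Gamma$ is bounded, nondecreasing and
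semialgebraic, and $\Gamma(r)\to g_*$ as $r\to0$ by compactness. We use the
following classical fact \cite{vdDM}: as $r\to0^+$, a semialgebraic function
of $r$ either vanishes identically or is equivalent to a nonzero multiple of a
rational power of $r$. We define $\gamma$ by $\Gamma(r)\sim cr^\gamma$, and we
set $\gamma=\infty$ if $\Gamma$ vanishes near $0$. Then $\gamma=0$ if and only
if $g_*>0$, and
\begin{equation}\label{eq:loj}
g\leq C\ell^{\kappa}\ \text{ for each real } \kappa \text{ with }
0<\kappa\leq\gamma,\qquad
g\leq g_*+C\ell^{\kappa_0}\ \text{ for some } \kappa_0\in(0,\tfrac12).
\end{equation}
The second inequality comes from the same fact applied to $\Gamma-g_*$.

\subsection{The adjoint observable}
Fix a strategy with Fisher information $F>0$. By convexity and monotonicity of
the Fisher information, we may assume that the initial state is pure and that
each outcome of each instrument has a single Kraus operator. The last
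measurement is viewed as an instrument with output space $\C$. The strategy
thus consists of $2n$ \emph{stages}, namely $n$ uses and $n$ instruments.

Let $f=\dot p/(\sqrt F\,p_0)$, with $f=0$ where $p_0=0$. Then
\begin{equation}\label{eq:score}
\sum_yp_0(y)f(y)^2=1,\qquad \sum_y\dot p(y)f(y)=\sqrt F .
\end{equation}
For each stage and each partial record, we define a Hermitian operator $X$ by
backward induction. At the end, $X=f(y)$. Before an instrument $(M_j)$, we set
$X=\sum_jM_j^*X_jM_j$, where $X_j$ is the operator which follows the outcome
$j$. Before a use, we set $X=V^*(X'\otimes1)V$, where $X'$ is the operator
which follows that use.

We now run the strategy at $\theta=0$ in the presence of an \emph{observer},
who measures the environment of each use in an orthonormal basis and tells the
controller nothing. Given all the outcomes so far, the state is a unit vector
$\psi$, and we write
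\[
X\psi=\langle\psi,X\psi\rangle\psi+s\eta,\qquad s\geq0,\quad\eta\perp\psi,
\quad\|\eta\|=1 .
\]
If $s=0$ the vector $\eta$ is arbitrary. After the last stage $s=0$, and
$\eta$ is not needed. Let $s_k$ be the value of $s$ and let
$W_k=\operatorname{span}(\psi,\eta)$, just before the $k$-th use. \emph{The
observer measures this use in a basis which attains the maximum defining
$\ell(W_k)$.} Since $\sum_eK_e\rho K_e^*=\Lambda_0(\rho)$ in every basis,
averaging over the outcomes of the observer gives back the states and the
record of the original strategy.

Every stage now has the same form. There are operators $A_j$ with
$\sum_jA_j^*A_j=1$, the state jumps to $A_j\psi/\|A_j\psi\|$ with probability
$\|A_j\psi\|^2$, and $X=\sum_jA_j^*X_jA_j$. For a use, the $A_j$ are the $K_e$
and all the $X_j$ equal $X'$. We introduce the \emph{defects}
\[
d_j=X_jA_j\psi-A_jX\psi,\qquad\delta=\sum_j\|d_j\|^2 .
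\]
Since $\sum_jA_j^*d_j=0$, we have
\begin{equation}\label{eq:pyth}
\sum_j\|X_jA_j\psi\|^2=\|X\psi\|^2+\delta .
\end{equation}
Hence $\E\|X\psi\|^2$ increases by $\E\delta$ at each stage, and its final
value is $1$ by (\ref{eq:score}). As $s\leq\|X\psi\|$, it follows that
\begin{equation}\label{eq:budget}
\E s_k^2\leq1,\qquad s_1^2+\sum_{\text{stages}}\E\delta\leq1 .
\end{equation}

\begin{lemma}\label{lem:variation}
One has $\sqrt F\leq\sum_{k=1}^n\E[s_k\,g(W_k)]+2\|\dot V\|\sqrt n$.
\end{lemma}
\begin{proof}
By (\ref{eq:score}) and the Leibniz rule, $\sqrt F$ is the sum over the $n$
uses of $2\,\E\operatorname{Re}\langle(X'\otimes1)V\psi,\dot V\psi\rangle$. We
write
\[
(X'\otimes1)V\psi=VX\psi+\sum_ed_e\otimes e .
\]
Since $V^*\dot V=-iH$, the first term contributes
\[
2\operatorname{Im}\langle X\psi,H\psi\rangle
=2s_k\operatorname{Im}\langle\eta,H\psi\rangle\leq s_k\,g(W_k).
\]
The second contributes at most $2\|\dot V\|\sqrt\delta$. By (\ref{eq:budget})
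and the Cauchy--Schwarz inequality, the sum of $\E\sqrt\delta$ over the uses
is at most $\sqrt n$.
\end{proof}

\subsection{The area estimate}
The number $s$ is the area spanned by $\psi$ and $X\psi$. A defect can
increase it by an amount of order $\sqrt\delta$, whereas (\ref{eq:budget})
controls only the sum of the $\delta$. We therefore work with the regularized
area $R=\sqrt{s^2+a^2}$.

\begin{proposition}\label{prop:area}
For every channel, every strategy as above and every $a>0$,
\[
\sum_{k=1}^n\E\big[s_k\,\ell(W_k)\,\mathbf 1_{s_k\geq a}\big]\leq\frac{136}{a}.
\]
\end{proposition}
\begin{proof}
Consider one stage, conditionally on the past, and let $\bar R$ be the mean of
$R$ after that stage. Subtracting the same real constant from $X$ and from all
the $X_j$ changes neither the defects nor the areas. So we may assume that
$X\psi=s\eta$. Set
\[
\psi_j=A_j\psi,\qquad\alpha_j=\|\psi_j\|,\qquad
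\chi_j=X_j\psi_j=sA_j\eta+d_j .
\]
Let $b_j$ and $c_j$ be the norms of the components of $\chi_j$ orthogonal and
parallel to $\psi_j$. Both vanish if $\psi_j=0$. With
$\beta_j=(b_j^2+a^2\alpha_j^2)^{1/2}$, we have
$\bar R=\sum_j\alpha_j\beta_j$ and $\sum_j\alpha_j^2=1$, while
(\ref{eq:pyth}) gives $\sum_j\beta_j^2=R^2+\delta-\sum_jc_j^2$. Expanding
$\sum_j(\beta_j-R\alpha_j)^2$, we obtain the identity
\begin{equation}\label{eq:identity}
2R(\bar R-R)=\delta-\sum_j\big[c_j^2+(\beta_j-R\alpha_j)^2\big].
\end{equation}
In particular $\bar R-R\leq\delta/a$ at every stage.

Suppose now that the stage is a use, with plane $W$, and that $s\geq a$. Then
$R\leq\sqrt2\,s$, so that
\[
\beta_j+R\alpha_j\leq b_j+(1+\sqrt2)s\alpha_j\leq\sqrt6\,(b_j+s\alpha_j).
\]
Since $\beta_j^2-R^2\alpha_j^2=b_j^2-s^2\alpha_j^2$, we deduce
$(\beta_j-R\alpha_j)^2\geq\frac16(b_j-s\alpha_j)^2$. Choose
$\zeta_j\perp\psi_j$ of norm $\alpha_j$, in the direction of the orthogonal
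component of $\chi_j$ when that component is nonzero. Then
$\|\chi_j-s\zeta_j\|^2=c_j^2+(b_j-s\alpha_j)^2$, and the sum in
(\ref{eq:identity}) is at least $\frac16\sum_j\|\chi_j-s\zeta_j\|^2$.

The linear map $\psi\mapsto\psi_j$, $\eta\mapsto\zeta_j$ has equal singular
values, and it agrees with $A_j$ on $\psi$. By (\ref{eq:weyl}),
\[
s\,\Delta_W(A_j)\leq2\|sA_j\eta-s\zeta_j\|\leq2\|\chi_j-s\zeta_j\|+2\|d_j\| .
\]
By the choice of the basis, this gives
$s^2\ell(W)\leq8\sum_j\|\chi_j-s\zeta_j\|^2+8\delta$. Hence
$2R(\bar R-R)\leq\frac76\delta-\frac1{48}s^2\ell(W)$. Using
$a\leq R\leq\sqrt2\,s$ and $96\sqrt2<136$, we get
\[
\bar R-R\leq\frac\delta a-\frac{s\,\ell(W)}{136}.
\]
We take expectations and sum over all the stages. The initial value of $R$ is
at most $a+s_1^2/a$ and its final value is $a$. The conclusion follows from
(\ref{eq:budget}).
\end{proof}

The scales $a$ are put together by the next lemma, in which
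\[
B_\kappa(T)=\begin{cases}
T^{1-\kappa}&\text{if }0<\kappa<1/2,\\
\sqrt{T\log T}&\text{if }\kappa=1/2,\\
\sqrt T&\text{if }1/2<\kappa<1.
\end{cases}
\]

\begin{lemma}\label{lem:sum}
Let $\nu$ be a measure of total mass $T\geq2$, and let $s\geq0$ and
$0\leq\lambda\leq\lambda_0$ be measurable functions. Assume that
$\int s^2d\nu\leq T$ and that $\int_{s\geq a}s\lambda\,d\nu\leq136/a$ for all
$a>0$. Then $\int s\lambda^\kappa d\nu\leq CB_\kappa(T)$, where $C$ depends
only on $\kappa$ and $\lambda_0$.
\end{lemma}
\begin{proof}
Let $J=\lceil\frac12\log_2T\rceil$. The set $\{s<2^{-J}\}$ contributes at most
$\lambda_0^\kappa\sqrt T$. Put $\Omega_0=\{s\geq1\}$ and
$\Omega_j=\{2^{-j}\leq s<2^{1-j}\}$ for $1\leq j\leq J$. The numbers
$T_j=2^j\int_{\Omega_j}s\,d\nu$ satisfy $T_0\leq T$, and
$T_j\leq2\nu(\Omega_j)$ for $j\geq1$. Their sum is thus at most $3T$. By
H\"older's inequality,
\[
\int_{\Omega_j}s\lambda^\kappa d\nu\leq(2^{-j}T_j)^{1-\kappa}(136\cdot2^j)^\kappa
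=136^\kappa\,2^{j(2\kappa-1)}\,T_j^{1-\kappa}.
\]
If $\kappa\neq1/2$, we bound $T_j$ by $3T$ and sum the geometric progression
over $0\leq j\leq J$. If $\kappa=1/2$, we use
$\sum_j\sqrt{T_j}\leq\sqrt{3T(J+1)}$.
\end{proof}

\begin{proposition}\label{prop:upper}
If $g\leq g_0+C\ell^\kappa$ on all planes, with $g_0\geq0$ and $0<\kappa<1$,
then $\sqrt{F_n}\leq g_0n+C'B_\kappa(n)$ for $n\geq2$.
\end{proposition}
\begin{proof}
We use Lemma \ref{lem:variation} and the bound $\E s_k\leq1$. The remaining
sum $\sum_k\E[s_k\ell(W_k)^\kappa]$ is estimated by Lemma \ref{lem:sum}, where
$\nu$ is the product of the counting measure on $\{1,\dots,n\}$ with the law
of the trajectory. The hypotheses are (\ref{eq:budget}) and Proposition
\ref{prop:area}.
\end{proof}

\subsection{Approximate recovery}
We turn to the lower bound. A plane which leaks little to the environment is
approximately correctable \cite{BO}. We need this principle with no loss in
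the exponent, and we give a direct proof based on the operator of Fuchs and
Caves \cite{FC}.

\begin{lemma}\label{lem:recovery}
For every plane $W$, there are a finite-dimensional space $\cG$, an isometry
$J:\cK\to W\otimes\cG$ and a unit vector $\omega\in\cG\otimes\cE$ such that
\[
\|(J\otimes1)V\psi-\psi\otimes\omega\|^2\leq8(\dim\cE)^2\,\ell(W)
\]
for all unit vectors $\psi\in W$.
\end{lemma}
\begin{proof}
Choose an orthonormal basis $(e_i)$ of $\cE$ for which the restrictions $K_i$
of $K_{e_i}$ to $W$ satisfy $\Tr K_i^*K_j=2\lambda_i\delta_{ij}$. Then
$\sum_i\lambda_i=1$, and we keep only the indices $1,\dots,r$ with
$\lambda_i>0$. Define $K:W\otimes\C^r\to\cK$ by
$K(\psi\otimes\ket i)=K_i\psi$. We write $K^*K=D+B$ with
$D=1\otimes\operatorname{diag}(\lambda_i)$, so that the $2\times2$ blocks
$B_{ij}$ are traceless.

Lemma \ref{lem:basic}(ii) gives $\|B_{ii}\|_2^2\leq2\lambda_i\ell(W)$. For
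$i\neq j$, we apply it to $K^{(u)}=(K_i+uK_j)/\sqrt2$ with $u^4=1$. The mean
over $u$ of $\bar u\,(K^{(u)*}K^{(u)})^0$ is $B_{ij}/2$, whence
$\|B_{ij}\|_2^2\leq4(\lambda_i+\lambda_j)\ell(W)$. Therefore
\[
b^2:=\sum_{i,j}\frac{2\|B_{ij}\|_2^2}{\lambda_i+\lambda_j}\leq8r^2\ell(W).
\]

The operator $N=D^{-1/2}(D^{1/2}K^*KD^{1/2})^{1/2}D^{-1/2}$ is nonnegative and
satisfies $NDN=K^*K$. Set $\varepsilon=\|D^{1/2}(N-1)\|_2$ and
$Y=(N-1)(N+1)^{-1}$. We have $Y^2\leq(N-1)^2$, so that
\[
\sum_{i,j}\tfrac12(\lambda_i+\lambda_j)\|Y_{ij}\|_2^2=\Tr DY^2\leq\varepsilon^2 .
\]
The Cauchy--Schwarz inequality now gives
$\varepsilon^2=\Tr D(N^2-1)Y=\Tr BY\leq b\,\varepsilon$, that is,
$\varepsilon\leq b$.

Since $NDN=K^*K$, there is an isometry $J$ on the range of $K$ with
$JK=D^{1/2}N$. We extend it to $\cK$, enlarging $\C^r$ to a space $\cG$. With
$\omega=\sum_i\sqrt{\lambda_i}\,\ket i\otimes e_i$, the vector to be estimated
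is $\sum_iD^{1/2}(N-1)(\psi\otimes\ket i)\otimes e_i$. Its norm is at most
$\varepsilon$.
\end{proof}

\begin{proposition}\label{prop:lower}
There is a constant $C$, depending only on $\dim\cE$, such that for every
plane $W$
\[
F_n\geq n^2\,\big(1-C\ell(W)\big)_+^{2n}\,
\big(g(W)-C\|\dot V\|\sqrt{\ell(W)}\big)_+^2 .
\]
\end{proposition}
\begin{proof}
Let $\ket0,\ket1$ be an orthonormal eigenbasis of $H_W$. We consider the
recovery channel $\mathcal R(\rho)=\Tr_\cG J\rho J^*$ and the number
\[
z(\theta)=\bra0\,\mathcal R\Lambda_\theta(\ket0\bra1)\,\ket1 .
\]
We prepare $(\ket0+\ket1)/\sqrt2$ and apply $\mathcal R\Lambda_\theta$ $n$
times, conjugating each round by an independent uniform power of the gate
$\operatorname{diag}(1,i)$. On average, each round multiplies the entry
$\bra0\rho\ket1$ by $z(\theta)$. We then measure the observable
$e^{i\phi}\ket1\bra0+e^{-i\phi}\ket0\bra1$, which has values $\pm1$ and mean
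$\operatorname{Re}(e^{i\phi}z(\theta)^n)$. For a suitable $\phi$, this gives
\begin{equation}\label{eq:ramsey}
F_n\geq n^2|z(0)|^{2n-2}|\dot z|^2 .
\end{equation}

Let $\varepsilon^2$ be the bound in Lemma \ref{lem:recovery}. Put
$U_\theta=(J\otimes1)V_\theta$ and
$u_j(\theta)=(\bra j\otimes1)U_\theta\ket j$, so that
$z=\langle u_1,u_0\rangle$. At $\theta=0$, the lemma gives
$\|u_j-\omega\|\leq\varepsilon$ and $\|u_j\|^2\geq1-\varepsilon^2$. Hence
\[
\operatorname{Re}z(0)=\tfrac12\big(\|u_0\|^2+\|u_1\|^2-\|u_0-u_1\|^2\big)
\geq1-3\varepsilon^2 .
\]
Moreover,
\[
\dot z=\big\langle\ket0\otimes u_1,\dot U\ket0\big\rangle
+\big\langle\dot U\ket1,\ket1\otimes u_0\big\rangle .
\]
The vectors $\ket0\otimes u_1$ and $\ket1\otimes u_0$ lie within
$2\varepsilon$ of $U_0\ket0$ and $U_0\ket1$, and $U_0^*\dot U=-iH$. Thus
$|\dot z+i(H_{00}-H_{11})|\leq4\varepsilon\|\dot V\|$. We insert these two
estimates in (\ref{eq:ramsey}).
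\end{proof}

\subsection{Classification of the growth laws}
We can now state the main result.

\begin{proposition}\label{prop:main}
For every channel $\Lambda_\theta$ as in the introduction, $\gamma$ is
rational or infinite, and the following holds for $n\geq2$.
\begin{itemize}
\item If $\gamma=0$, then $g_*>0$ and
$g_*^2n^2\leq F_n\leq g_*^2n^2+Cn^{2-\kappa_0}$ for some $\kappa_0>0$.
\item If $0<\gamma<1/2$, then $cn^{2-2\gamma}\leq F_n\leq Cn^{2-2\gamma}$.
\item If $\gamma=1/2$, then $cn\leq F_n\leq Cn\log n$.
\item If $\gamma>1/2$, and in particular if $\cH$ contains no code, then
$cn\leq F_n\leq Cn$.
\end{itemize}
Consequently $F_n/n^2\to g_*^2$ and
$\log F_n/\log n\to\max(1,2-2\gamma)$. The Heisenberg limit is attainable if
and only if there is a code $W\subset\cH$ on which $H_W$ is not scalar.
\end{proposition}
\begin{proof}
The upper bounds follow from (\ref{eq:loj}) and Proposition \ref{prop:upper}.
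We take $(g_0,\kappa)=(g_*,\kappa_0)$ in the first case, and
$(g_0,\kappa)=(0,\min(\gamma,3/4))$ in the others.

Since $\dot\Lambda\neq0$, one use followed by a measurement can give positive
information. Repeating this experiment gives $F_n\geq cn$. If $\gamma=0$, we
apply Proposition \ref{prop:lower} to a code with $g(W)=g_*$. If
$0<\gamma<1/2$ and $n$ is large, we apply it to a plane with
$\ell(W)\leq1/n$ and $g(W)=\Gamma(1/n)\geq cn^{-\gamma}$. Then
$\sqrt{\ell(W)}=o(g(W))$ and $(1-C\ell(W))^{2n}$ is bounded below, so that
$F_n\geq cn^{2-2\gamma}$.
\end{proof}

It follows that $\min(\gamma,1/2)$ does not depend on the dilation
$V_\theta$. If $H\in\cS$, then $H=V^*(1\otimes h)V$ for a Hermitian $h$, and
the dilation $(1\otimes e^{i\theta h})V_\theta$ has $g=0$. The last case thus
contains the known linear bound for such channels.

\section{Applications and examples}\label{sec:examples}
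\subsection{The two-level case}
\begin{proposition}\label{prop:qubit}
Let $\cH=\cK=\C^2$. If $\Lambda_0$ is not a unitary channel, then
$F_n\asymp n$.
\end{proposition}
\begin{proof}
The only plane is $\C^2$. If it were a code, the nonzero operators $K_i$ in
the proof of Lemma \ref{lem:recovery} would be multiples of isometries with
orthogonal ranges in $\C^2$. There would be only one of them, and $\Lambda_0$
would be unitary. Hence $\gamma=\infty$.
\end{proof}

This improves the bound $O(n^{3/2})$ of \cite{Zhou} to $O(n)$. It also shows
that measurement and feed-forward do not restore the Heisenberg limit.

\subsection{The size of the ancilla}
Our examples are built from the following noise. Given Hermitian operators
$Q_1,\dots,Q_N$ of norm at most $1/2$, their \emph{weak measurement} is the
channel with the $2N$ Kraus operators
\[
\Big(\frac{1\pm Q_j}{2N}\Big)^{1/2}\otimes\ket{j,\pm}.
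\]
The orthonormal labels $\ket{j,\pm}$ belong to the output, so the controller
knows the outcome. These operators have orthogonal ranges, and the Kraus span
is $\operatorname{span}(1,Q_1,\dots,Q_N)$.

\begin{proposition}\label{prop:ancilla}
Let $2\leq r\leq d$. There is a channel with input space $\C^d$ such that,
with a noiseless ancilla of dimension $m$, one has $F_n\asymp n^2$ if
$m\geq r$ and $F_n=O(n\log n)$ if $m<r$.
\end{proposition}
\begin{proof}
Let $Z=\sum_{i=1}^rz_i\ket i\bra i$ be Hermitian, traceless and of rank $r$.
The channel is $e^{-i\theta Z}$ followed by a weak measurement whose Kraus
span is the orthogonal complement $Z^\perp$. With the ancilla,
$H=Z\otimes1$ and $\cS=Z^\perp\otimes1$. We identify the vectors of
$\C^d\otimes\C^m$ with $d\times m$ matrices, so that
$\langle A,(Q\otimes1)A'\rangle=\Tr QA'A^*$.

If $m\geq r$, we use the code of \cite{ZZPJ}. It is spanned by the unit
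vectors $A_0$ and $A_1$ proportional to
$\sum\sqrt{|z_i|}\,\ket i\otimes\ket i$, the sum running over $z_i>0$ and over
$z_i<0$ respectively. Then $A_0A_1^*=0$, and $A_0A_0^*-A_1A_1^*$ is a positive
multiple of $Z$. This plane is therefore a code with $g>0$.

If $m<r$, let $W$ be any plane and let $A_0,A_1$ be an orthonormal eigenbasis
of $H_W$, with the larger eigenvalue first. By Lemma \ref{lem:basic}(iii), the
components of $A_0A_1^*$ and of $A_0A_0^*-A_1A_1^*$ in $Z^\perp$ are
$O(\sqrt{\ell(W)})$. Their scalar products with $Z$ are $0$ and $g(W)$. Hence
\[
(A_0+A_1)(A_0-A_1)^*=\frac{g(W)}{\Tr Z^2}\,Z+O\big(\sqrt{\ell(W)}\big).
\]
The left side has rank less than $r$. Comparing the $r$-th singular values, we
get $g\leq C\sqrt\ell$, that is, $\gamma\geq1/2$.
\end{proof}

\subsection{Fractional exponents}
\textbf{A three-level example}: On $\C^3$, apply $e^{-i\theta H}$ with
$H=\ket2\bra3+\ket3\bra2$, and then the weak measurement of
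$Q_1=\frac12\ket3\bra3$. Let $x=\|P_W\ket3\|$. The compression of
$\ket3\bra3$ to $W$ has eigenvalues $x^2$ and $0$, so $\ell(W)\geq cx^4$ by
Lemma \ref{lem:basic}(iii). For a unit vector $e$, the eigenvalues of
$(K_e^*K_e)_W$ are at least $1/4$ and differ by at most $x^2/4$, so
$\ell(W)\leq Cx^4$. We always have $g(W)\leq4x$, and
$g(W)=2x\sqrt{1-x^2}$ for the plane spanned by $\ket1$ and
$\sqrt{1-x^2}\,\ket2+x\ket3$. Hence $\gamma=1/4$ and
\[
F_n\asymp n^{3/2}.
\]
\textbf{A general model}: Let $\cH=\C^k\otimes\C^2$ with $k\geq2$. Let $Z$ be
Hermitian on $\cH$, and let $Q_1,\dots,Q_N$ be Hermitian on $\C^k$, of norm at
most $1/2$. The channel has two branches of probability $1/2$, with orthogonal
outputs and orthogonal environments:
\begin{itemize}
\item in the first, $e^{-i\theta Z}$ is applied and the factor $\C^k$ is lost;
\item in the second, the operators $Q_j\otimes\sigma_z$ are weakly measured.
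\end{itemize}
Thus $H=Z/2$. For a unit vector $v\in\C^k$, we set $W_v=v\otimes\C^2$ and
$\varepsilon(v)=\max_j|\langle v,Q_jv\rangle|$.

\begin{lemma}\label{lem:model}
Let $0<\kappa\leq1/2$. Assume that $g(W_v)\leq C\varepsilon(v)^{2\kappa}$ for
all unit vectors $v$, and that $g(W_v)\geq c\,\varepsilon(v)^{2\kappa}>0$
along a sequence with $\varepsilon(v)\to0$. Then $\gamma=\kappa$.
\end{lemma}
\begin{proof}
The compression of $K_e^*K_e$ to $W_v$ is a nonnegative combination of $1$ and
of the operators $1\pm\langle v,Q_jv\rangle\sigma_z$. The singular values of
$K_e$ on $W_v$ thus satisfy
$\mu_1^2-\mu_2^2\leq\varepsilon(v)(\mu_1^2+\mu_2^2)$, whence
$(\mu_1-\mu_2)^2\leq\varepsilon(v)^2(\mu_1^2+\mu_2^2)$. Summing over a basis
gives $\ell(W_v)\leq2\varepsilon(v)^2$, and so $\gamma\leq\kappa$.

Now let $W$ be any plane. Let $\lambda_1\geq\lambda_2\geq\cdots$ be the
eigenvalues of $\varrho=\Tr_{\C^2}P_W$, and let $v$ be a unit eigenvector for
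$\lambda_1$. For $e\in\C^k$, the Kraus operator $2^{-1/2}\bra e\otimes1$ of
the first branch maps $W$ to $\C^2$, and its determinant is a quadratic form
in $\bar e$. This form vanishes at some unit vector $e$ in the span of the
first two eigenvectors. For this $e$ we have $\mu_2=0$, so that
\[
\ell(W)\geq\mu_1^2=\tfrac12\langle e,\varrho e\rangle\geq\tfrac12\lambda_2 .
\]
Hence $\|P_W-P_{W_v}\|_2^2=2\sum_{i\geq2}\lambda_i\leq C\ell(W)$. Since
$Q_j\otimes\sigma_z\in\cS$, Lemma \ref{lem:basic} gives
$\varepsilon(v)\leq C\sqrt{\ell(W_v)}\leq C\sqrt{\ell(W)}$. Finally,
$g(W)\leq g(W_v)+C\sqrt{\ell(W)}\leq C\ell(W)^\kappa$.
\end{proof}

\begin{proposition}\label{prop:rational}
For every rational $\beta\in[1,2]$, there is a channel with
$F_n\asymp n^\beta$.
\end{proposition}
\begin{proof}
The values $1$ and $2$ occur in Propositions \ref{prop:qubit} and
\ref{prop:ancilla}. Otherwise write $\beta=2-p/q$ with integers $0<p<q$, and
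take $k=q+1$ with coordinates $v_0,\dots,v_q$. As Hermitian forms
$\langle v,Q_jv\rangle$, we take small positive multiples of the real and
imaginary parts of
\[
\bar v_0v_{i+1}-\bar v_1v_i\quad(1\leq i<q)\qquad\text{and}\qquad\bar v_0v_q .
\]
We take $Z=Q_0\otimes\sigma_z$ with
$\langle v,Q_0v\rangle=\operatorname{Re}\bar v_0v_p$, so that
$g(W_v)=|\operatorname{Re}\bar v_0v_p|$.

To bound this quantity we may assume $v_0\neq0$. Put $x=|v_1/v_0|$,
$b_i=|v_0v_i|$ and $\varepsilon=\varepsilon(v)$. Then
\[
b_1=|v_0|^2x,\qquad|b_{i+1}-xb_i|\leq C\varepsilon,\qquad b_q\leq C\varepsilon .
\]
If $x\geq1$, then $b_i\leq b_{i+1}+C\varepsilon$, and so
$b_p\leq C\varepsilon$. If $x\leq1$, then $b_i=|v_0|^2x^i+O(\varepsilon)$, and
so
\[
b_p\leq(|v_0|^2x^q)^{p/q}+C\varepsilon\leq C\varepsilon^{p/q}.
\]
In both cases $g(W_v)\leq C\varepsilon^{p/q}$. For $v$ proportional to
$(1,x,\dots,x^q)$ with $x\to0^+$, we have $\varepsilon(v)\asymp x^q$ and
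$g(W_v)\asymp x^p$. Lemma \ref{lem:model} gives $\gamma=p/(2q)$, and
Proposition \ref{prop:main} applies.
\end{proof}

\subsection{The critical case}
The logarithm in Proposition \ref{prop:main} cannot be removed.

\begin{proposition}\label{prop:log}
In the general model, take $k=2$, $N=1$, $Q_1=\sigma_z/2$ and
$Z=Q_1\otimes\sigma_y$. Then $F_n\asymp n\log n$.
\end{proposition}
\begin{proof}
Here $g(W_v)=\varepsilon(v)$, so $\gamma=1/2$ and $F_n\leq Cn\log n$.

For the lower bound we use feedback. Given the record, the unnormalized state
of the second qubit will be of the form
$p\,(\ket0\bra0+\theta w\sigma_x)+o(\theta)$, with $w\geq0$ known to the
controller. Initially $w=0$. Before each use, the controller chooses
$x\in[0,1/3]$ and prepares the first qubit in a state $v$ with
$\langle v,Q_1v\rangle=x$.

In the first branch, the state $\rho$ of the second qubit becomes
$\rho-i\theta x[\sigma_y,\rho]+o(\theta)$, so $w$ becomes $w+x$. In the second
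branch, the outcome $\pm$ sends $v\otimes\ket0$ and $v\otimes\ket1$ to
$v'\otimes\ket0$ and $v''\otimes\ket1$, where $\|v'\|^2=(1\pm x)/4$ and
$\|v''\|^2=(1\mp x)/4$. A unitary controlled by the second qubit turns $v'$
and $v''$ into positive multiples of one vector. The form of the state is then
preserved, and $w^2$ is multiplied by $\xi=(1\mp x)/(1\pm x)$. Conditionally
on the second branch, the outcomes have probabilities $(1\pm x)/2$, whence
\[
\xi\geq\tfrac12,\qquad\E\xi=1,\qquad
\E(\xi-1)^2=\frac{4x^2}{1-x^2}\leq\frac92x^2 .
\]
A final measurement of $\sigma_x$ gives the Fisher information $4\E w_n^2$,
where $w_n$ is the last value of $w$.

We write $y=w^2$ and we set
\[
L=\log(y+3),\qquad x=\frac{L}{36\sqrt{y+3}}\leq\frac1{36},\qquad
\Phi(y)=\int_0^y\frac{dt}{\log(t+3)} .
\]
Since $(w+1)^2+3\leq(y+3)^2$, the first branch increases $\Phi$ by at least
$(2wx+x^2)/(2L)$. On $[y/2,\infty)$ we have $|\Phi''|\leq8/((y+3)L^2)$. By
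Taylor's formula, the second branch decreases $\Phi$ on average by at most
$18w^2x^2/L^2\leq wx/(2L)$. The mean increase in one use is therefore at least
\[
\frac{wx+x^2}{4L}\geq\frac{y+1}{4\cdot36^2\,(y+3)}\geq\frac1{12\cdot36^2}.
\]
As $\Phi$ is concave, $\Phi(\E w_n^2)\geq\E\Phi(w_n^2)\geq cn$. Since
$\Phi(y)\sim y/\log y$, we conclude that $\E w_n^2\geq cn\log n$.
\end{proof}

\section{The Lindblad case}\label{sec:lindblad}
We now consider the equation
\[
\frac{d\rho}{dt}=\mathcal L_\theta(\rho)=-i[H_0+\theta Z,\rho]
+\sum_{j=1}^N\Big(L_j\rho L_j^*-\frac12\{L_j^*L_j,\rho\}\Big)
\]
on $\cH$, where $Z$ is not scalar. The controller may apply adaptive
instruments at any finite set of times in $[0,T]$, and $F(T)$ is the supremum
of the Fisher information. In this section, $g(W)$ is the difference between
the eigenvalues of $Z_W$, and a \emph{code} is a plane on which all the $L_j$
and $L_i^*L_j$ have scalar compressions.

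For small $\tau>0$, we put $M_\tau=(1-\tau\sum_jL_j^*L_j)^{1/2}$ and we
introduce the isometries
\[
V_\theta^\tau=(e^{-i\tau H_0}\otimes1)
\Big(M_\tau\otimes\ket0+\sqrt\tau\sum_jL_j\otimes\ket j\Big)e^{-i\tau\theta Z}.
\]
The associated channel $\Lambda^\tau_\theta$ and its derivative in $\theta$
agree with those of $e^{\tau\mathcal L_\theta}$ up to $O(\tau^2)$. Its signal
Hamiltonian is $\tau Z$, and $\|\dot V^\tau\|=\tau\|Z\|$. Let $\ell_\tau$ be
its leakage.

\begin{lemma}\label{lem:limit}
As $\tau\to0$, the functions $\ell_\tau/\tau$ converge uniformly to a
continuous semialgebraic function $\ell$, which vanishes exactly on the codes.
\end{lemma}
\begin{proof}
The leakage does not depend on $H_0$, so we take $H_0=0$. For a unit vector
$e$, the operator $K_e$ is a scalar plus $\sqrt\tau M$, with $M$ bounded
uniformly in $e$ and $\tau$. For a unitary $U$ we have
$\Delta_{UW}(K_e)=\Delta_W(U^*K_eU)$. By (\ref{eq:weyl}), the functions
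$\sqrt{\ell_\tau/\tau}$ are therefore uniformly bounded and uniformly
Lipschitz. Being semialgebraic in $(\tau,W)$, they have a pointwise limit
which is semialgebraic. The convergence is uniform by equicontinuity.

If $W$ is a code, replacing $M_\tau$ by $1$ makes every $\Delta_W(K_e)$
vanish, so $\ell_\tau(W)=O(\tau^2)$. Conversely, let
$A=c_0+\sum_{j\geq1}c_jL_j$ with $\sum_{j\geq1}|c_j|^2=1$. There is a unit
vector $e$ with $K_e=\sqrt\tau\,(A+O(\tau))$, whence
$\Delta_W(A)^2\leq\ell(W)$. If $\ell(W)=0$, all the $(A^*A)_W$ are scalar, and
$W$ is a code by polarization.
\end{proof}

We define $g_*$ and $\gamma$ from $g$ and $\ell$ as in section
\ref{sec:discrete}.

\begin{proposition}\label{prop:lindblad}
The conclusions of Proposition \ref{prop:main} hold for $T\geq3$, with $n$,
$F_n$ and $H$ replaced by $T$, $F(T)$ and $Z$. In particular, a two-level
system with at least one non-scalar $L_j$ has $F(T)\asymp T$.
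\end{proposition}
\begin{proof}
Fix a strategy. We replace each free evolution, of length $t$, by
$\lfloor t/\tau\rfloor$ uses of $\Lambda_\theta^\tau$. This gives a discrete
strategy with $n$ uses, where $n\tau\to T$. The law of the record and its
derivative converge as $\tau\to0$, so the original Fisher information is at
most the lower limit of the discrete ones. By Lemma \ref{lem:variation}, the
square root of the latter is at most
\[
\sum_k\tau\,\E[s_k\,g(W_k)]+2\tau\|Z\|\sqrt n ,
\]
and the last term tends to $0$. If $g\leq g_0+C\ell^\kappa$, then
$g\leq g_0+o(1)+C(\ell_\tau/\tau)^\kappa$ by Lemma \ref{lem:limit}. We apply
Lemma \ref{lem:sum} with $\lambda=\ell_\tau(W_k)/\tau$, giving the weight
$\tau$ to each use. This is allowed because the constant in Proposition
\ref{prop:area} does not depend on the channel. In the limit we obtain
\[
\sqrt{F(T)}\leq g_0T+CB_\kappa(T).
\]

For the lower bound, we take $\tau=T/n$ and run the strategy of Proposition
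\ref{prop:lower}, with the recovery built for $V^\tau$. Passing from
$\Lambda^\tau_\theta$ to $e^{\tau\mathcal L_\theta}$ changes $z$ and $\dot z$
by $O(\tau^2)$. Thus $|z(0)|\geq1-C\tau\ell(W)-o(\tau)$ and
$|\dot z|\geq\tau g(W)-o(\tau)$. Letting $n\to\infty$ in (\ref{eq:ramsey}), we
get
\[
F(T)\geq T^2g(W)^2e^{-2CT\ell(W)}
\]
for every plane $W$. Some plane has $g(W)>0$, so repeated runs of unit length
also give $F(T)\geq cT$. We conclude as in Proposition \ref{prop:main}.
\end{proof}

\section{Physical conclusions}
Error correction was known to be a sufficient tool for reaching the Heisenberg
limit. Propositions \ref{prop:main} and \ref{prop:lindblad} show that, for a
device of fixed size, the existence of an exact code carrying the signal is
also necessary. No feedback scheme can make up for its absence, and none can
improve on the leading constant of the best code. For instance, the model of
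\cite{LZCJ} which has no useful ancilla-free code satisfies
$F(T)=O(T^{2-\epsilon})$ for some $\epsilon>0$, whatever the controls.

The alternative between $n$ and $n^2$ depends on having a large enough
ancilla. With bounded memory, one can approach a code which is blind to the
signal, and trade signal strength against lifetime. The exponent $\gamma$
measures this trade. Fractional laws are known in the number of entangled
probes, when the interrogation time is optimized \cite{Chaves}. Here they
appear for a fixed channel and a fixed device.

When $\gamma<1/2$, the optimal order is reached by repeating one recovery
operation, with random phase gates, and measuring once at the end. When
$\gamma>1/2$, it is reached by independent short experiments. Adapting the
plane to the record can change the order only when $\gamma=1/2$, and then by
at most a factor $\log n$. In this critical case we have determined the
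exponent and shown that the upper bound is attained, but we have not
determined the exact order for each channel.

\end{document}
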